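\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newcommand{\ha}{\mathsf{HA}}
\newcommand{\pa}{\mathsf{PA}}
\newcommand{\MP}{\mathsf{MP}}
\newcommand{\isig}{\mathrm{I}\Sigma_1}
\newcommand{\M}{\mathsf{iGLM}}
\newcommand{\Sm}{\mathsf{Sm}}
\newcommand{\LB}{\mathcal{L}_\Box}
\newcommand{\bbox}{\blacksquare}
\newcommand{\les}{\leq_\Sigma}
\newcommand{\fin}{\hfill$\lozenge$}
\setlist[itemize]{itemsep=0pt}

\begin{document}

\begin{center}
{\Large Provability Logic and Markov's Principle}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

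\begin{abstract}
We determine the provability logic of $\ha+\MP$, Heyting Arithmetic with Markov's Principle. The logic is decidable and has a finite semantics. It is the $\Box$-fragment of an explicit extension of intuitionistic L\"ob logic with one auxiliary modality. The primitive recursive form of Markov's Principle yields the same logic. The proof uses a Solovay function driven by two provability predicates, one ordinary and one slow, a device due to Visser and Zoethout.

We also determine the $\Sigma_1$-provability logic and the true provability logic of $\ha+\MP$, and we show that admissibility of propositional rules in this theory is decidable.

\medskip\noindent
\textit{Keywords \& Phrases}. Provability Logic, Constructivism, Markov's Principle, Admissible Rules
\end{abstract}

\tableofcontents

\section{Introduction}

A theory that contains enough arithmetic can reason about its own proofs. Its \emph{provability logic} consists of the modal formulae that become theorems whenever we replace the letters by sentences and read $\Box$ as formalized provability. In 1976, Solovay \cite{Solovay} showed that the provability logic of Peano Arithmetic, $\pa$, is L\"ob's logic. Constructive theories have proved much harder, because they verify their own closure under rules that they cannot derive. For Heyting Arithmetic, $\ha$, the case where the letters stand for $\Sigma_1$-sentences was settled by Ardeshir and Mojtahedi \cite{AM}, and again by Visser and Zoethout \cite{VZ}. The full logic of $\ha$ was found by Mojtahedi \cite{Moj} in 2022.

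The same question arises for the other standard systems of constructive arithmetic; see \cite{BV} for a survey of this circle of problems. We consider $\ha+\MP$, where $\MP$ is \emph{Markov's Principle}: a search that cannot fail to terminate does terminate. The provability logic of this theory is incomparable with that of $\ha$. It gains the principle $\neg\neg\Box A\to\Box A$, and it loses the principle
\begin{equation}\label{KP}
\Box(\neg A\to B\vee C)\to\Box((\neg A\to B)\vee(\neg A\to C)).
\end{equation}
Two fragments of it are known. Smory\'nski \cite{Smo} showed that the formulae without $\Box$ are just the theorems of intuitionistic propositional logic, and Visser \cite{Vclosed} characterized the formulae without letters. We know of no earlier axiomatization or decision procedure for the whole logic. The same goes for the admissible propositional rules of $\ha+\MP$, whereas those of $\ha$ are well understood \cite{Vrules,Vsub,Iem}.

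In this paper we solve these problems. We define a system $\M$ and a class of finite structures, called \emph{charts}, and we prove:
\begin{quote}
\emph{A modal formula is in the provability logic of $\ha+\MP$ if and only if it is a theorem of $\M$, if and only if it holds in every chart. This condition is decidable.}
\end{quote}
Like the system proposed for $\ha$ in \cite{Iempres}, our axiomatization uses an auxiliary binary modality. The charts and the decision procedure involve only $\Box$.

The key idea comes from \cite{VZ}. There, a Solovay function moves along two relations, each governed by its own provability predicate, and an absorption law ensures that the slow moves do not disturb the meaning of the box. In \cite{VZ}, this function embeds Kripke models into theories that prove the completeness principle $A\to\Box A$. That principle is unavailable to us, so we give the function a narrower task. We run it in $\pa$ and let it decide only which $\Sigma_1$-sentences hold. Ordinary provability supplies the counterexamples to boxed formulae, and slow provability supplies the counterexamples to implications. The letters are then realized by propositional combinations of these $\Sigma_1$-sentences.

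We have several further debts. The plan of reducing arbitrary realizations to $\Sigma_1$-realizations by a propositional substitution is that of \cite{Moj}. Our substitution adapts Ghilardi's construction of projective unifiers \cite{Ghi}, and tight predecessors are taken from Iemhoff \cite{Iem}. The observation that Markov's Principle survives the addition of a root to a Kripke model, provided that a copy of the root is added as a leaf, is Smory\'nski's \cite{Smo}. It is the reason why a chart has a distinguished terminal type at every node.

The paper is organized as follows. Section~\ref{pre} contains the arithmetical tools, the system $\M$ and its soundness. In Section~\ref{charts}, we turn an underivable formula into a chart. In Section~\ref{arith}, we turn a chart into an arithmetical counterexample, which gives the main theorem. Section~\ref{appl} treats admissible rules and the true provability logic.

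\section{Prerequisites}\label{pre}

We first fix our notation and recall a convenient form of slow provability. Then we prove the closure property of $\ha+\MP$ on which the paper rests, and we express it in a modal system.

\subsection{Theories and Their Fragments}

We work in the language $\{0,\mathsf S,+,\times\}$. A \emph{$\Sigma_1$-formula} is a formula built from $\Delta_0$-formulae by $\wedge$, $\vee$ and $\exists$. The empty disjunction is $\bot$, and the empty conjunction is $\top:=\bot\to\bot$.

\begin{defi}
The scheme $\MP$ consists of the universal closures of the formulae
\[\forall x\,(\chi\vee\neg\chi)\wedge\neg\neg\exists x\,\chi\to\exists x\,\chi.\]
Its restriction to $\Delta_0$-formulae $\chi$ is called $\MP_0$. \fin
\end{defi}

Over $\ha$, the scheme $\MP_0$ is equivalent to $\neg\neg S\to S$ for $\Sigma_1$-formulae $S$, and hence to the primitive recursive Markov Principle.

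\begin{conv}
Throughout, $T$ is either $\ha+\MP$ or $\ha+\MP_0$. \fin
\end{conv}

Thus $\ha\subseteq T\subseteq\pa$, and $T$ is sound. Fix a finite set of axioms of $\ha$ that implies intuitionistic $\isig$. Let $T_n$ consist of this set and the axioms of $T$ with G\"odel number at most $n$. We write $\Box$ and $\Box_n$ for formalized intuitionistic provability from $T$ and from $T_n$. We write $\bbox$ and $\bbox_n$ for \emph{classical} provability from the same axioms, so that $\bbox$ is provability in $\pa$.

These predicates are written with one existential quantifier in front of a $\Delta_0$-formula, and a witness bounds the code of a proof. In particular, if $n$ witnesses $\Box\varphi$, then $\Box_n\varphi$. Free variables under a box are replaced by their numerals, as usual. We call a statement \emph{verifiable} if its formalization is provable in classical $\isig$. We use the derivability conditions, L\"ob's Theorem and formalized $\Sigma_1$-completeness without comment, and we need two further standard facts.

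\begin{prop}\label{standard}
\leavevmode
\begin{itemize}
\item[\textup{(i)}] $\pa$ is verifiably $\Pi_2$-conservative over $\ha$. In particular, an implication between $\Sigma_1$-sentences that is provable in $\pa$ is provable in $\ha$, and $\vdash_\pa\bbox S\to\Box S$ for every $\Sigma_1$-sentence $S$.
\item[\textup{(ii)}] For every sentence $\varphi$, there are primitive recursive functions that, verifiably, send each $n$ to a $T$-proof of $\Box_n\varphi\to\varphi$ and to a $\pa$-proof of $\bbox_n\varphi\to\varphi$.
\end{itemize}
\end{prop}

For (i), see \cite{Fri}. Item (ii) is the essential reflexivity of extensions of $\ha$ in the same language, which is obtained from cut elimination and partial truth definitions; see \cite{Tro,Vsub}.

\subsection{Slow Provability}

Slow provability originates in \cite{FRW} and was developed in \cite{HP}. We use the version from \cite{Vabs}, which grew out of a suggestion by Pakhomov. The results of this subsection are not new, but the proofs are short enough to include.

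\begin{defi}
Let $\Sm(n)$ say that every $\Sigma_1$-sentence having a $\pa$-proof with code at most $n$ is true. We put
\[\triangle\varphi\ :\leftrightarrow\ \exists n\,(\Sm(n)\wedge\bbox_n\varphi).\]
By collection, this predicate is equivalent in $\pa$ to one with a single existential quantifier in front of a $\Delta_0$-formula, and we take it in that form. \fin
\end{defi}

\begin{lem}\label{slow}
\leavevmode
\begin{itemize}
\item[\textup{(i)}] There is a primitive recursive function that, verifiably, sends each $n$ to a $\pa$-proof of $\Sm(n)$.
\item[\textup{(ii)}] $\pa$ proves that $\triangle$ is closed under classical logic, that $\triangle\varphi\to\bbox\varphi$, and that $S\to\triangle S$ for $\Sigma_1$-sentences $S$.
\item[\textup{(iii)}] \textup{(Absorption)} $\vdash_\pa\bbox\triangle\varphi\to\bbox\varphi$ for every sentence $\varphi$.
\end{itemize}
\end{lem}

\begin{proof}
(i) List the proofs of $\Sigma_1$-sentences with code at most $n$. Combine them with the Tarski biconditionals for these sentences and a proof that the list is complete.

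(ii) For closure under logic, take the larger of two values of $n$. The second claim is immediate, and the third follows from $\Sm(0)$ and $S\to\bbox_0S$.

(iii) By diagonalization, take a $\Sigma_1$-sentence $\rho$ such that
\[\vdash_\pa\rho\leftrightarrow\exists n\,(\bbox_n\varphi\wedge\text{$\rho$ has no $\pa$-proof with code at most $n$}).\]
Then $\vdash_\pa\triangle\varphi\to\rho$. Indeed, suppose $\Sm(n)$ and $\bbox_n\varphi$. If $\rho$ has a proof with code at most $n$, then $\rho$ holds by $\Sm(n)$; otherwise it holds by its definition.

Now reason in $\pa$ and assume $\bbox\triangle\varphi$. Then $\rho$ has a $\pa$-proof $j$. Since $\pa$ proves both $\rho$ and the fact that $j$ is a proof of $\rho$, it proves $\bbox_j\varphi$. Proposition~\ref{standard}(ii) gives $\bbox\varphi$.
\end{proof}

\subsection{A Closure Property for Markov's Principle}

The next lemma takes the place that Visser's rules have in the study of $\ha$. Its proof uses a formalized Aczel slash \cite{Acz} combined with truth; compare the translations in \cite{Vsub}. It will be important that the fragment $T_{m(n)}$ in the conclusion does not depend on the size of the given proof.

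\begin{lem}\label{slash}
Let $H$ be a sentence $S\wedge\bigwedge_{i<k}(\varphi_i\to\psi_i)$ with $S\in\Sigma_1$. There is a primitive recursive function $m$ such that, verifiably, for all $n$:
\[\text{if}\quad\vdash_{T_n}H\to\bigvee_{i<k}\varphi_i,\qquad\text{then}\quad\vdash_{T_{m(n)}}H\to\bigvee_{i<k}\Box_n(H\to\varphi_i).\]
\end{lem}

\begin{proof}
Fix $n$, and write $\boxplus\chi$ for $\chi\wedge\Box_n(H\to\chi)$. Over $T_0$, the operator $\boxplus$ preserves intuitionistic consequence. We define a translation $(\cdot)^\circ$ that fixes atomic formulae and $\bot$, commutes with $\wedge$, $\vee$ and $\exists$, and satisfies
\[(\chi\to\chi')^\circ=(\chi^\circ\to\chi'^\circ)\wedge\boxplus(\chi\to\chi'),\qquad
(\forall x\,\chi)^\circ=\forall x\,\chi^\circ\wedge\boxplus\forall x\,\chi.\]
It commutes with substitution of terms up to equivalence in $T_0$, since $T_0$ verifies that $T_n$ evaluates closed terms. We establish four properties.

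(a) \emph{$T_0$ proves $\chi^\circ\to\boxplus\chi$.} This is an induction on $\chi$. The atomic case is $\Sigma_1$-completeness, the cases of $\wedge,\vee,\exists$ follow since $\boxplus$ preserves consequence, and the cases of $\to,\forall$ hold by definition.

(b) \emph{$T_0$ proves $\chi\to\chi^\circ$ for $\chi\in\Sigma_1$.} Again we use induction on $\chi$. For implications and bounded universal quantifiers, the conjuncts with $\boxplus$ follow from $\Sigma_1$-completeness, and (a) takes care of the antecedents.

(c) \emph{If $\Gamma\vdash\chi$ in intuitionistic predicate logic, then $\Gamma^\circ\vdash_{T_0}\chi^\circ$.} We use induction on a natural deduction. Each inference is simulated by the same inference, except that introducing $\to$ or $\forall$ requires the extra conjunct $\boxplus\chi$. By (a), the translated open assumptions $\Gamma^\circ$ yield $\boxplus\gamma$ for each $\gamma\in\Gamma$. The given derivation of $\chi$ from $\Gamma$ then yields $\boxplus\chi$.

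(d) \emph{$T$ proves $\alpha^\circ$ for each axiom $\alpha$ of $T_n$.} As $T$ proves $\boxplus\alpha$, we may disregard the conjuncts with $\boxplus$ that belong to the initial universal quantifiers and to the main implication of $\alpha$. This settles the basic axioms. For an induction axiom with formula $\chi$, assume the translation of its antecedent. Induction for $\chi^\circ$ gives $\forall x\,\chi^\circ$, while (a) and $\boxplus\alpha$ give $\boxplus\forall x\,\chi$.

For an instance of Markov's Principle, assume $(\forall x\,(\chi\vee\neg\chi))^\circ$ and $(\neg\neg\exists x\,\chi)^\circ$. By (a), the untranslated formulae hold too, so the same instance provides an $x$ such that $\chi$. For this $x$ we have $\chi^\circ\vee(\neg\chi)^\circ$. The second disjunct implies $\neg\chi$ by (a), so $\chi^\circ$ holds, as required.

Now suppose that $T_n$ proves $H\to\bigvee_i\varphi_i$. By (c) and (d), $T$ proves $H^\circ\to\bigvee_i\varphi_i^\circ$. Reason in $T$, and assume $H$ and $\neg\bigvee_i\Box_n(H\to\varphi_i)$. By (a), we have $\neg\varphi_i^\circ$ for all $i$. We also have $\boxplus(\varphi_i\to\psi_i)$, so $(\varphi_i\to\psi_i)^\circ$ holds. By (b), so does $S^\circ$. Thus $H^\circ$ holds, and we reach a contradiction. This proves
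\[H\to\neg\neg\bigvee_i\Box_n(H\to\varphi_i),\]
and $\MP_0$ removes the double negation.

The given proof entered only through (c), which uses no axioms beyond $T_0$. All other axioms that we used can be listed primitive recursively in $n$, and this defines $m$. The whole argument is a primitive recursive transformation of proofs, whose correctness is established by $\Sigma_1$-induction on formulae and derivations. So it is verifiable.
\end{proof}

\subsection{The Logic $\M$}

The language $\LB$ has the connectives $\bot,\wedge,\vee,\to,\Box$ and two sorts of letters, \emph{ordinary letters} and \emph{$\Sigma$-letters}. The language $\LB^+$ has, in addition, a binary modality $[A]B$. It is read as: `$A$ is provable, and $B$ is provable in the fragment determined by the first proof of $A$'. The \emph{$\Sigma$-formulae} are built by $\wedge$ and $\vee$ from $\bot$, $\top$, the $\Sigma$-letters and all formulae $\Box A$ and $[A]B$.

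\begin{defi}
A \emph{realization} $\sigma$ sends ordinary letters to arithmetical sentences and $\Sigma$-letters to $\Sigma_1$-sentences. We extend it to $\LB^+$ by letting it commute with the propositional connectives, and putting $\sigma(\Box A)=\Box\sigma A$ and
\[\sigma([A]B)=\exists n\,(\text{$n$ is the least witness of $\Box\sigma A$}\wedge\Box_n\sigma B).\]
We write $\mathsf{PL}(T)$ for the set of $A\in\LB$ such that $\vdash_T\sigma A$ for all realizations $\sigma$. \fin
\end{defi}

The members of $\mathsf{PL}(T)$ with only ordinary letters form the \emph{provability logic} of $T$. Those with only $\Sigma$-letters form its \emph{$\Sigma_1$-provability logic}. So we treat both logics at once.

\begin{defi}
The system $\M$, in the language $\LB^+$, has as axioms all instances of intuitionistic tautologies and the following schemes, where $S$ ranges over $\Sigma$-formulae:
\begin{itemize}
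\item[(K)] $\Box(A\to B)\to(\Box A\to\Box B)$;
\item[(L)] $\Box(\Box A\to A)\to\Box A$;
\item[(C)] $S\to\Box S$;
\item[(M)] $\neg\neg S\to S$;
\item[(R)] $\Box A\to\Box([A]B\to B)$;
\item[(V)] $\Box A\to\Box\bigl(H\to\bigvee_{i<k}[A](H\to B_i)\bigr)$, where $H$ is $S\wedge\bigwedge_{i<k}(B_i\to C_i)$ and $A$ is $H\to\bigvee_{i<k}B_i$.
\end{itemize}
Its rules are modus ponens, necessitation $A/\Box A$, and the converse rule $\Box A/A$. \fin
\end{defi}

\begin{prop}\label{sound}
If $\vdash_\M A$, then $\vdash_T\sigma A$ for every realization $\sigma$.
\end{prop}

\begin{proof}
The schemes (K) and (L) and the first two rules are standard, and the third rule is correct because $T$ is sound. Realizations send $\Sigma$-formulae to $\Sigma_1$-sentences, which gives (C) and (M).

The realizations of (R) and (V) are implications between $\Sigma_1$-sentences, so we may reason in $\pa$. Assume $\Box\sigma A$, with least witness $n$. Then $\Box_n\sigma A$. Moreover, $T$ proves that $n$ is the least witness, so it proves $\sigma([A]B)\leftrightarrow\Box_n\sigma B$ for each relevant $B$. Now (R) follows from Proposition~\ref{standard}(ii), and (V) from Lemma~\ref{slash}.
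\end{proof}

\begin{rem}
Here is a typical consequence of the axioms in $\LB$. Let $H$ be as in (V). The disjunction in the conclusion of (V) is a $\Sigma$-formula, so by (M) it already follows from $\neg\neg H$. Applying (R), we obtain
\[\vdash_\M\Box\Bigl(H\to\bigvee_iB_i\Bigr)\to\Box\Bigl(\neg\neg H\to\bigvee_i(H\to B_i)\Bigr).\]
This is a formalized Visser rule with the extra hypothesis $\neg\neg H$.

Without such a hypothesis, even \eqref{KP} fails. Take $\Sigma_1$-sentences $S,S'$ that are incompatible in $\ha$ and separately consistent with $\pa$, as provided by Rosser's construction. Then $T$ proves $\neg\neg(S\vee S')\to S\vee S'$. By Lemma~\ref{slash} and soundness, $T$ has the disjunction property. So \eqref{KP} would make $T$ prove $S'\to S$ or $S\to S'$, and hence refute one of the two sentences. \fin
\end{rem}

\section{A Modal Completeness Theorem}\label{charts}

In this section, we extract finite counterexamples from the canonical model of $\M$. No arithmetic is involved.

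\subsection{Prime Theories}

A \emph{prime theory} is a set of $\LB^+$-formulae that contains the theorems of $\M$, is closed under modus ponens, omits $\bot$, and contains a disjunct of each of its disjunctions. In this section, derivations from assumptions use only theorems of $\M$ and modus ponens. As usual, a set that does not derive $B$ extends to a prime theory that omits $B$.

For a prime theory $x$, let $\Sigma(x)$ be the set of its $\Sigma$-formulae, and let $x^\Box=\{B\mid\Box B\in x\}$. The set $x^\Box$ is closed under derivability. We write $x\les y$ if $\Sigma(x)\subseteq\Sigma(y)$, and $xRy$ if $x^\Box\subseteq y$. By (C), and since boxed formulae are $\Sigma$-formulae,
\begin{equation}\label{canon}
xRy\ \text{ implies }\ x\les y,\qquad x\les yRz\ \text{ implies }\ xRz.
\end{equation}

\begin{lem}\label{witness}
Let $x$ be a prime theory.
\begin{itemize}
\item[\textup{(i)}] If $\Box B\notin x$, then there is a prime theory $y$ with $xRy$, $\Box B\in y$ and $B\notin y$.
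\item[\textup{(ii)}] There is a prime theory $x'\supseteq x$ with $\Sigma(x')=\Sigma(x)$, such that $B\to C\notin x'$ implies $B\in x'$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By (L), the formula $\Box B\to B$ is not in $x^\Box$. So $x^\Box\cup\{\Box B\}$ does not derive $B$.

(ii) Add to $x$ the negations of all $\Sigma$-formulae outside $x$. If the result were inconsistent, then $x$ would contain $\neg\neg\bigvee_iS_i$ for certain $\Sigma$-formulae $S_i\notin x$. This contradicts (M) and primeness. Let $x'$ be a maximal consistent extension. It contains $\neg B$ whenever it omits $B$, so it is prime and has the stated properties.
\end{proof}

The next lemma is our only use of (R) and (V).

\begin{lem}\label{pred}
Let $u,y_0,\ldots,y_l$ be prime theories such that $uRy_j$ and $y_0\les y_j$ for all $j\leq l$. Put $\Delta=\bigcap_jy_j$. Then there is a prime theory $r\subseteq\Delta$ with $uRr$ and $y_0\les r$, such that $B\to C\in\Delta\setminus r$ implies $B\in r$.
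\end{lem}

\begin{proof}
Call a set \emph{safe} if it derives no finite disjunction of formulae outside $\Delta$. We claim that
\[\Gamma=u^\Box\cup\Sigma(y_0)\cup\{B\to C\mid B\notin\Delta,\ C\in\Delta\}\]
is safe. Suppose not. Then $u^\Box$ contains a formula $A=H\to\bigvee_{i<k}B_i$, where
\[H=S\wedge\bigwedge_{i<k}(B_i\to C_i),\qquad S\in\Sigma(y_0),\quad B_i\notin\Delta,\quad C_i\in\Delta.\]
Here we have made the two lists of formulae $B_i$ agree, by adding disjuncts and adding conjuncts $B_i\to\top$. Notice that $H\in\Delta$. By (V) and $uRy_0$, there is an $i$ such that $[A](H\to B_i)\in y_0$. This is a $\Sigma$-formula, so it lies in every $y_j$. By (R) and $uRy_j$, we get $B_i\in y_j$ for all $j$, contradicting $B_i\notin\Delta$.

Let $r$ be a maximal safe extension of $\Gamma$. It is closed under derivability and included in $\Delta$. If $r\cup\{B\}$ and $r\cup\{C\}$ are both unsafe, then so is $r\cup\{B\vee C\}$; hence $r$ is prime. Finally, suppose that $B\to C\in\Delta$ and $B\notin r$. Then $r\cup\{B\}$ derives a disjunction of formulae $B'\notin\Delta$. For each of these, $B'\to(B\to C)$ is in $\Gamma$. So $r\cup\{B\}$ derives $C$, and $B\to C\in r$.
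\end{proof}

\subsection{Types and Charts}

Fix a finite set $\Phi\subseteq\LB$ that is closed under subformulae. Its \emph{$\Sigma$-atoms} are the $\Sigma$-letters and the boxed formulae in it.

\begin{defi}
\leavevmode
\begin{itemize}
\item[(i)] A \emph{type} is a set $t\subseteq\Phi\setminus\{\bot\}$ that is closed under modus ponens, contains a conjunction from $\Phi$ iff it contains both conjuncts, and contains a disjunction from $\Phi$ iff it contains some disjunct.
\item[(ii)] A type $t$ is a \emph{tight predecessor} of a set $Q$ of types if $t$ is included in every member of $Q$, and every implication $B\to C\in\Phi\setminus t$ that belongs to all members of $Q$ satisfies $B\in t$ and $C\notin t$.
\item[(iii)] A type is \emph{terminal} if it is a tight predecessor of $\emptyset$. \fin
\end{itemize}
\end{defi}

Consider a finite tree $(W,\preceq)$ with least element $1$, in which every edge is marked either \emph{slow} or \emph{fast}. Accordingly, we speak of the slow and fast children of a node. We write $w\sqsubset v$ if $w\prec v$ and the path from $w$ to $v$ contains a fast edge. Thus $w_0\preceq w\sqsubset v\preceq v_0$ implies $w_0\sqsubset v_0$.

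\begin{defi}
A \emph{chart} over $\Phi$ is such a tree, together with a set of types $Z_w$ and two types $t_w,c_w\in Z_w$ for each $w\in W$, subject to the following conditions.
\begin{itemize}
\item[(C1)] If $w\preceq v$, then $Z_v\subseteq Z_w$. Every type in $Z_w$ contains the $\Sigma$-atoms of $c_w$.
\item[(C2)] The type $c_w$ is terminal, and $t_w$ is a tight predecessor of $\{c_w\}\cup\{t_v\mid v\text{ a slow child of }w\}$. If $w$ has no slow child, then $t_w=c_w$.
\item[(C3)] Every $Q\subseteq Z_w$ with $c_w\in Q$ has a tight predecessor in $Z_w$.
\item[(C4)] If $\Box B\in c_w$ and $w\sqsubset v$, then $B\in\bigcap Z_v$. If $\Box B\in\Phi\setminus c_w$, then $w$ has a fast child $v$ with $B\notin t_v$.
\end{itemize}
A formula $A\in\Phi$ \emph{holds} in the chart if $A\in t_1$. \fin
\end{defi}

One may think of $w$ as a state of information about $\Sigma_1$-sentences, and of $Z_w$ as the set of types that remain possible in that state. The type $c_w$ will describe classical truth in the state $w$.

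\begin{thm}\label{chartthm}
Let $u,x$ be prime theories with $uRx$. There is a chart over $\Phi$ such that $t_1=x\cap\Phi$ and $u^\Box\cap\Phi\subseteq\bigcap Z_1$, and such that $c_1=t_1$ if $t_1$ is terminal. Its height is at most $(|\Phi|+1)^2$, and every node has at most $|\Phi|$ children.
\end{thm}

\begin{proof}
We grow a tree whose nodes $w$ carry pairs $(u_w,x_w)$ of prime theories with $u_wRx_w$. The node $1$ carries $(u,x)$. A node $w$ receives the following children.
\begin{itemize}
\item For each $B\to C\in\Phi\setminus x_w$ with $B\notin x_w$, a slow child carrying $(u_w,y)$, where $y\supseteq x_w\cup\{B\}$ and $C\notin y$.
\item For each $\Box B\in\Phi\setminus x_w$, a fast child carrying $(x_w,y)$, with $y$ as in Lemma~\ref{witness}(i).
\end{itemize}
By \eqref{canon}, $w\preceq v$ implies $x_w\les x_v$. A fast edge adds a boxed formula from $\Phi$, so a branch has at most $|\Phi|$ fast edges. A slow edge enlarges $x_w\cap\Phi$, so at most $|\Phi|$ slow edges occur in succession. This gives the bounds.

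If $w$ has no slow child, let $x'_w=x_w$. Otherwise, obtain $x'_w$ from $x_w$ by Lemma~\ref{witness}(ii). Put
\[t_w=x_w\cap\Phi,\qquad c_w=x'_w\cap\Phi,\qquad Z_w=\{y\cap\Phi\mid u_wRy\text{ and }x_w\les y\}.\]
Then $t_w,c_w\in Z_w$. Condition (C2), the second halves of (C1) and (C4), and the claims about the node $1$ hold by construction.

For the first half of (C1), we may assume that $v$ is a child of $w$. The slow case is clear. In the fast case $u_v=x_w$, and by \eqref{canon}, $x_wRy$ implies both $x_w\les y$ and $u_wRy$.

For (C3), represent the members of $Q$ by theories $y_j$ as in the definition of $Z_w$, with $y_0=x'_w$. Apply Lemma~\ref{pred} to $u_w$ and these theories. The type $r\cap\Phi$ lies in $Z_w$ and is a tight predecessor of $Q$.

For the first half of (C4), let $\Box B\in c_w$ and $w\sqsubset v$. Let $w_0$ be the source of the last fast edge between $w$ and $v$. Then $u_v=x_{w_0}$ and $x'_w\les x_w\les x_{w_0}$. So $\Box B\in u_v$, which gives $B\in\bigcap Z_v$.
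\end{proof}

\section{An Arithmetical Completeness Theorem}\label{arith}

Until Section~\ref{mainsec}, we fix a chart over $\Phi$. First we express the formulae of $\Phi$ in terms of new propositional letters $s_w$, one for each node. Then a Solovay function turns these letters into $\Sigma_1$-sentences. Finally, we show that the composition respects $\Box$.

\subsection{Definition of the Substitution}

Write $s_w^+$ for $\bigvee_{v\succ w}s_v$. Let $\Theta$ be the conjunction of the following propositional formulae, for $w,v\in W$:
\[s_1,\qquad s_v\to s_w\ \ (w\preceq v),\qquad\neg(s_w\wedge s_v)\ \ (w,v\text{ incomparable}),\qquad\neg\neg s_w^+\to s_w^+.\]
A \emph{model} is a finite intuitionistic Kripke model $(K,\leq,\Vdash)$ for the letters $s_w$, not necessarily rooted, that forces $\Theta$ everywhere. Each point $a$ of a model has a \emph{label} $\ell(a)\in W$, determined by: $a\Vdash s_w$ iff $w\preceq\ell(a)$. The function $\ell$ is monotone.

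We call $a$ \emph{settled} if $\ell(b)=\ell(a)$ for all $b\geq a$. A point with label $w$ does not force $s_w^+$, so it does not force $\neg\neg s_w^+$. Therefore:
\begin{equation}\label{settled}
\text{every point lies below a settled point with the same label.}
\end{equation}

\begin{defi}
The \emph{intended model} $K_0$ has two points $w$ and $w'$ for each $w\in W$, both with label $w$. We put $w\leq v$ and $w\leq v'$ whenever $v$ is reached from $w$ by zero or more slow edges. The points $w'$ are maximal. \fin
\end{defi}

This is a model, since every point lies below a maximal point with the same label.

\begin{prop}\label{subst}
There is a map $\theta$ from $\Phi$ to propositional formulae in the letters $s_w$ such that:
\begin{itemize}
\item[\textup{(i)}] $\theta$ commutes with $\bot,\wedge,\vee,\to$, and $\theta B=\bigvee\{s_w\mid B\in c_w\}$ for every $\Sigma$-atom $B$;
\item[\textup{(ii)}] in $K_0$, we have $w\Vdash\theta B$ iff $B\in t_w$, and $w'\Vdash\theta B$ iff $B\in c_w$;
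\item[\textup{(iii)}] if $B\in\bigcap Z_w$, then $\Theta\wedge s_w\to\theta B$ is an intuitionistic tautology.
\end{itemize}
\end{prop}

\begin{proof}
Call a property of points \emph{definable} if it is a Boolean combination of properties `$a\Vdash F$', the same combination in all models. Such a property can be written as a conjunction of clauses `$a\nVdash F_i$ or $a\Vdash G_i$'. It then holds at all $b\geq a$ iff $a\Vdash\bigwedge_i(F_i\to G_i)$. So the definable properties are closed under quantification over $b\geq a$, and an upward closed definable property is expressed by a single formula.

We construct in stages, simultaneously in all models, an upward closed set $D$ and an assignment $\tau$ of types to its points. We maintain three conditions.
\begin{itemize}
\item[(a)] $\tau(a)\in Z_{\ell(a)}$ and $\tau(a)\subseteq c_{\ell(a)}$.
\item[(b)] $\tau$ is monotone, and for $B\to C\in\Phi\setminus\tau(a)$ there is a $b\geq a$ with $B\in\tau(b)$ and $C\notin\tau(b)$.
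\item[(c)] For every type $t$, the property `$a\in D$ and $\tau(a)=t$' is definable.
\end{itemize}
Initially, $D$ is the set of settled points and $\tau(a)=c_{\ell(a)}$. Condition (b) holds since the $c_w$ are terminal.

For $w\in W$ and $t\in Z_w$, the \emph{step} $(w,t)$ is the following operation. For $b\notin D$, let $Q(b)=\{\tau(d)\mid b\leq d\in D\}$. We add to $D$ all $a\notin D$ such that
\begin{center}
for every $b\geq a$ outside $D$, we have $\ell(b)=w$ and $t$ is a tight predecessor of $Q(b)$,
\end{center}
and we put $\tau(a)=t$ for these points. The new set is upward closed. Condition (a) is preserved since $c_w\in Q(a)$ by \eqref{settled}. Condition (b) is preserved by the definition of a tight predecessor, and (c) by the first paragraph.

We first perform the steps $(w,t_w)$, treating children before their parents. We claim that this gives $\tau(w)=t_w$ and $\tau(w')=c_w$ in $K_0$. The points $w'$ are settled, and so are the points $w$ without slow children, for which $t_w=c_w$. Any other point $w$ is untouched before the step $(w,t_w)$. By then, all points strictly above it have their intended types. So $Q(w)$ consists of $c_w$, the types $t_v$ of the slow children, and some supersets of these. By (C2), the step gives $w$ the type $t_w$.

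Next we perform \emph{rounds}, each consisting of all possible steps in some fixed order. Let $D_j$ be the domain after $j$ rounds, and put
\[P_j(a)=\{(\ell(d),\tau(d))\mid a\leq d\in D_j\}.\]
We show by induction that $a\notin D_j$ implies $|P_j(a)|>j$. For $j=0$, this follows from \eqref{settled}. Suppose that $a\notin D_{j+1}$, and that $P=P_{j+1}(a)$ has at most $j+1$ elements. Consider any $b\geq a$ outside $D_j$. Then $P_j(b)\subseteq P$, so $P_j(b)=P$ by the induction hypothesis. Hence the set of pairs assigned above $b$ equals $P$ throughout round $j+1$.

By \eqref{settled}, $\ell(b)$ is the least label occurring in $P$. So all these points $b$ have the same label $w$. The set $Q$ of types occurring in $P$ contains $c_w$, and it is included in $Z_w$ by (a) and (C1). By (C3), it has a tight predecessor $t\in Z_w$. But then the step $(w,t)$ of round $j+1$ adds $a$ to the domain, a contradiction.

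Consequently, after $|W|\cdot2^{|\Phi|}$ rounds every point of every model has a type. For an ordinary letter $p\in\Phi$, the property $p\in\tau(a)$ is definable and upward closed. Let $\theta p$ express it, and extend $\theta$ to $\Phi$ as in (i). Then
\[a\Vdash\theta B\quad\text{iff}\quad B\in\tau(a)\qquad\text{for all }B\in\Phi.\]
For a $\Sigma$-atom $B$, both sides are equivalent to $B\in c_{\ell(a)}$, by (a) and (C1). The connectives are handled by (b) and the definition of a type. This proves (ii). If $a\Vdash s_w$, then $\tau(a)\in Z_w$, so (iii) follows from the finite model property of intuitionistic propositional logic.
\end{proof}

\subsection{Definition of the Solovay Function}

We add a new node $0$ below the tree, joined to $1$ by a fast edge. The letter $W$ continues to denote the original set of nodes. By the Diagonalization Lemma, we define a primitive recursive function $h$ together with the sentences
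\[S_w:\leftrightarrow\exists k\,(w\preceq h(k)),\qquad S_w^+:\leftrightarrow\bigvee_{v\succ w}S_v,\qquad\lambda_w:\leftrightarrow S_w\wedge\neg S_w^+,\]
where the $S_w$ are written as $\Sigma_1$-sentences. We put $h(0)=0$ and
\[h(k+1)=\begin{cases}
v&\text{if $k=\langle v,j\rangle$, $h(k)\sqsubset v$ and $j$ witnesses $\bbox\neg\lambda_v$;}\\
v&\text{if $k=\langle v,j\rangle$, $h(k)\prec v$ and $j$ witnesses $\triangle\neg\lambda_v$;}\\
h(k)&\text{otherwise.}
\end{cases}\]
This is a classical version of the function in \cite[Section 3.1]{VZ}. The theory $T_0$ proves that $h$ is monotone, that $S_v\to S_w$ for $w\preceq v$, and that $\neg(S_w\wedge S_v)$ for incomparable $w,v$. In $\pa$, the sentence $\lambda_w$ says that $w$ is the final value of $h$, and exactly one $\lambda_w$ holds.

\begin{lem}\label{solovay}
\leavevmode
\begin{itemize}
\item[\textup{(i)}] If $w\prec v$, then $\vdash_\pa\lambda_w\to\neg\triangle\neg\lambda_v$.
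\item[\textup{(ii)}] If $w\sqsubset v$, then $\vdash_\pa\lambda_w\to\neg\bbox\neg\lambda_v$.
\item[\textup{(iii)}] The sentence $\lambda_0$ is true, and $\nvdash_\pa\neg\lambda_v$ for all $v\in W$.
\item[\textup{(iv)}] If $w\in W$, then $\vdash_\pa\lambda_w\to\Box\bigvee_{v\sqsupset w}S_v$.
\end{itemize}
\end{lem}

\begin{proof}
(i), (ii) Reason in $\pa+\lambda_w$. All values of $h$ are $\preceq w$. So a witness $j$ of the relevant kind would give $h(\langle v,j\rangle+1)=v$, which is impossible.

(iii) If the final value of $h$ were some $v\neq0$, then $\pa$ would prove the false sentence $\neg\lambda_v$. So $\lambda_0$ is true. The second claim now follows from (ii).

(iv) We follow the absorption argument of \cite[Section 3.2]{VZ}. For $d\geq1$, let $U_d$ be the set of $v\succ w$ such that $w\sqsubset v$ or $v$ is at least $d$ edges above $w$. This set is upward closed. Let $\gamma_d$ be $\bigvee_{v\in U_d}S_v$, and let $\delta$ be the $\Sigma_1$-sentence $\exists k\,(h(k)=w)$. We claim that
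\begin{equation}\label{climb}
\vdash_\pa\delta\wedge\gamma_d\to\triangle\gamma_{d+1}.
\end{equation}
Assume $\delta\wedge\gamma_d$, and let $v$ be the final value of $h$. Then $v\in U_d$ and $\triangle S_v$. If $w\sqsubset v$, we are done. Otherwise, all edges between $w$ and $v$ are slow. Since $h$ visited $w$, it entered $v$ from a node on this path, so it did so by the second clause. This gives $\triangle\neg\lambda_v$, hence $\triangle S_v^+$, hence $\triangle\gamma_{d+1}$.

Now reason in $\pa+\lambda_w$. We have $\bbox\delta$ and $\bbox S_w$. Since $h$ entered $w$, we also have $\bbox\neg\lambda_w$, and therefore $\bbox\gamma_1$. By \eqref{climb} and absorption, $\bbox\gamma_d$ implies $\bbox\triangle\gamma_{d+1}$ and then $\bbox\gamma_{d+1}$. Once $d$ exceeds the height of the tree, we arrive at $\bbox\bigvee_{v\sqsupset w}S_v$. Proposition~\ref{standard}(i) allows us to replace $\bbox$ by $\Box$.
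\end{proof}

\begin{defi}
For a propositional formula $F$, we obtain $F^*$ by replacing $s_1$ with $\top$ and every other $s_w$ with $S_w$. The \emph{realization of the chart} is given by $\sigma p=(\theta p)^*$ for the letters $p\in\Phi$, and $\sigma p=\bot$ for the other letters. \fin
\end{defi}

By Proposition~\ref{subst}(i), $\sigma$ sends $\Sigma$-letters to $\Sigma_1$-sentences. Since $T$ contains $\MP_0$, we have $\vdash_T\Theta^*$. So Proposition~\ref{subst}(iii) yields
\begin{equation}\label{positive}
\vdash_T s_w^*\to(\theta B)^*\qquad\text{for }B\in\bigcap Z_w.
\end{equation}
Furthermore, forcing at a maximal point is classical truth. Hence, for $v\in W$,
\begin{equation}\label{classical}
\vdash_\pa\lambda_v\to F^*\ \text{ if }v'\Vdash F,\qquad\vdash_\pa\lambda_v\to\neg F^*\ \text{ if }v'\nVdash F.
\end{equation}
Because $s_1^*$ is $\top$, the same holds with $\lambda_0$ in place of $\lambda_v$ and $1'$ in place of $v'$.

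\subsection{Preservation of the Box}

We now show that a failure in the intended model yields an unprovable sentence. Each slow edge of the chart is crossed by one application of Lemma~\ref{slash}.

\begin{lem}\label{negative}
If $v\in W$ and $v\nVdash F$ in $K_0$, then $\vdash_\pa\Box(S_v\to F^*)\to\bbox\neg\lambda_v$.
\end{lem}

\begin{proof}
Let $\Psi$ consist of the subformulae of $F$ and all letters $s_w$. For $w\in W$, let $\Psi_w$ be the set of members of $\Psi$ forced at $w$, and put
\[\xi_w\ :=\ S_w\wedge\bigwedge_{G\in\Psi_w}G^*\to\bigvee_{G\in\Psi\setminus\Psi_w}G^*.\]
The sentence $S_v\to F^*$ implies $\xi_v$. So it suffices to find, for each $w\in W$, a primitive recursive function $g_w$ such that
\begin{equation}\label{bound}
\vdash_{\isig}\forall n\,(\Box_n\xi_w\to\bbox_{g_w(n)}\neg\lambda_w).
\end{equation}
We proceed by induction, treating children before their parents.

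Let $\Delta$ be the set of members of $\Psi$ that are forced at $w'$ and at all slow children of $w$. These are the members forced at all points strictly above $w$, so $\Psi_w\subseteq\Delta$. Put
\[H:=S_w\wedge\bigwedge_{E\in\Psi\setminus\Delta}\Bigl(E^*\to\bigwedge_{G\in\Delta}G^*\Bigr),\qquad N:=\bigvee_{E\in\Psi\setminus\Delta}E^*.\]
We first show, by induction on $G\in\Psi$, that $T_0+H$ proves $G^*$ if $G\in\Psi_w$, and proves $G^*\to N$ otherwise. A letter forced at $w$ follows from $S_w$. A letter not forced at $w$ is not forced at $w'$, so it gives a disjunct of $N$. The cases of $\bot,\wedge,\vee$ are immediate. For $G=G_0\to G_1$, there are four cases.
\begin{enumerate}
\item $G\in\Psi_w$ and $G_1\in\Psi_w$. Then $G_1^*$ is provable, and so is $G^*$.
\item $G\in\Psi_w$ and $G_1\notin\Psi_w$. Then $G_0\notin\Psi_w$, so $G_0^*$ implies $N$. Since $G\in\Delta$, the sentences $H$ and $N$ imply $G^*$. So $G_0^*\to G^*$ is provable, and hence $G^*$ is.
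\item $G\notin\Delta$. Then $G^*$ is a disjunct of $N$.
\item $G\in\Delta\setminus\Psi_w$. Then $G_0\in\Psi_w$ and $G_1\notin\Psi_w$, so $G^*$ implies $G_1^*$, which implies $N$.
\end{enumerate}
It follows that $T_0+\xi_w$ proves $H\to N$.

Now work in $\isig$ and assume $\Box_n\xi_w$. By Lemma~\ref{slash}, the theory $T_{m(n)}$ proves
\[H\to\bigvee_{E\in\Psi\setminus\Delta}\Box_n(H\to E^*).\]
We extend this proof to a $\pa$-proof of $\neg\lambda_w$, as follows.
\begin{quote}
Assume $\lambda_w$. Then $H$ holds by \eqref{classical}, so $\Box_n(H\to E^*)$ for some $E\in\Psi\setminus\Delta$.

If $w'\nVdash E$, then reflection for $\Box_n$ gives $E^*$, contradicting \eqref{classical}.

Otherwise, $E\notin\Psi_z$ for some slow child $z$ of $w$. Since $\Delta\subseteq\Psi_z$, the antecedent of $\xi_z$ implies $H$ in $T_0$. So $\Box_n\xi_z$, and \eqref{bound} for $z$ gives $\bbox_{g_z(n)}\neg\lambda_z$. Together with $\Sm(g_z(n))$, this yields $\triangle\neg\lambda_z$, contradicting Lemma~\ref{solovay}(i).
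\end{quote}
The added part uses finitely many fixed theorems of $\pa$, the computations of the numbers $g_z(n)$, and the proofs supplied by Proposition~\ref{standard}(ii) and Lemma~\ref{slow}(i). It is therefore primitive recursive in $n$ alone. Taking for $g_w(n)$ a bound on $m(n)$ and on the axioms of the added part, we obtain \eqref{bound}.
\end{proof}

We call the chart \emph{reflexive} if $\Box B\in c_1$ implies $B\in\bigcap Z_1$. This case will be needed for the true provability logic.

\begin{thm}\label{embed}
For all $B\in\Phi$, we have $\vdash_T S_1\to(\sigma B\leftrightarrow(\theta B)^*)$. If the chart is reflexive, then the hypothesis $S_1$ can be omitted.
\end{thm}

\begin{proof}
Let $\eta$ be $\top$ if the chart is reflexive, and $S_1$ otherwise. We prove $\vdash_T\eta\to(\sigma B\leftrightarrow(\theta B)^*)$ by induction. Only the step for a formula $\Box B$ needs an argument. Since $\vdash_T\eta\to\Box\eta$, the induction hypothesis gives $\vdash_T\eta\to(\Box\sigma B\leftrightarrow\Box(\theta B)^*)$. It remains to prove in $T$ that
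\[\eta\to\bigl(\Box(\theta B)^*\leftrightarrow(\theta\Box B)^*\bigr).\]
This amounts to two implications between $\Sigma_1$-sentences. So we may reason in $\pa$ and distinguish cases according to the final value of $h$.

Suppose $\lambda_w$ with $w\in W$. By \eqref{classical} and Proposition~\ref{subst}(ii), the sentence $(\theta\Box B)^*$ holds iff $\Box B\in c_w$. If $\Box B\in c_w$, then (C4) and \eqref{positive} give $\Box(S_v\to(\theta B)^*)$ for all $v\sqsupset w$. So $\Box(\theta B)^*$ follows from Lemma~\ref{solovay}(iv). If $\Box B\notin c_w$, then (C4) provides a fast child $v$ of $w$ with $v\nVdash\theta B$. By Lemma~\ref{negative}, $\Box(\theta B)^*$ would imply $\bbox\neg\lambda_v$, which Lemma~\ref{solovay}(ii) excludes.

Suppose $\lambda_0$. This is compatible with $\eta$ only if the chart is reflexive. Now $(\theta\Box B)^*$ holds iff $\Box B\in c_1$. If $\Box B\in c_1$, then $B\in\bigcap Z_1$, and \eqref{positive} gives $\Box(\theta B)^*$. If $\Box B\notin c_1$, we argue as before with a fast child $v$ of $1$, using $0\sqsubset v$.
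\end{proof}

\subsection{The Completeness Theorem}\label{mainsec}

We can now put the pieces together.

\begin{thm}\label{main}
Let $T$ be $\ha+\MP$ or $\ha+\MP_0$. For $A\in\LB$, the following are equivalent:
\begin{itemize}
\item[\textup{(i)}] $A\in\mathsf{PL}(T)$;
\item[\textup{(ii)}] $A$ holds in every chart over the set of subformulae of $A$;
\item[\textup{(iii)}] $\vdash_\M A$.
\end{itemize}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii). Suppose that $A\notin t_1$ in some chart, and let $\sigma$ be the realization of that chart. If $\vdash_T\sigma A$, then $\vdash_TS_1\to(\theta A)^*$ by Theorem~\ref{embed}. Since $1\nVdash\theta A$, Lemma~\ref{negative} and the soundness of $\pa$ give $\vdash_\pa\neg\lambda_1$. This contradicts Lemma~\ref{solovay}(iii).

(ii)$\Rightarrow$(iii). Suppose that $\nvdash_\M A$. By the converse of necessitation, $\nvdash_\M\Box A$. Take a prime theory $u$ that omits $\Box A$, and then a prime theory $x$ with $uRx$ and $A\notin x$. Theorem~\ref{chartthm} yields a chart in which $A$ does not hold.

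(iii)$\Rightarrow$(i). This is Proposition~\ref{sound}.
\end{proof}

\begin{cor}\label{decidable}
The theories $\ha+\MP$ and $\ha+\MP_0$ have the same provability logic and the same $\Sigma_1$-provability logic. Both logics are decidable.
\end{cor}

\begin{proof}
Condition (ii) does not mention $T$. By the proof above, it suffices to check it for charts within the bounds of Theorem~\ref{chartthm}. Up to isomorphism there are finitely many of these, and they can be listed effectively.
\end{proof}

\section{Applications of the Construction}\label{appl}

We draw two further consequences. The first concerns the rules under which $T$ is closed, and the second is the analogue of Solovay's second completeness theorem.

\subsection{The Admissible Rules of $\ha+\MP$}

Let $A$ and $B$ be formulae without modalities and with only ordinary letters. The rule $A/B$ is \emph{admissible} in $T$ if $\vdash_T\sigma A$ implies $\vdash_T\sigma B$ for every realization $\sigma$.

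\begin{thm}
The rule $A/B$ is admissible in $T$ if and only if $\vdash_\M\Box A\to\Box B$. Consequently, admissibility in $T$ is decidable, it is the same for $\ha+\MP$ and $\ha+\MP_0$, and $T$ verifies every instance of each of its admissible rules.
\end{thm}

\begin{proof}
If $\vdash_\M\Box A\to\Box B$, then the rule is admissible by Proposition~\ref{sound} and the soundness of $T$.

Otherwise, there are prime theories $u,x$ with $\Box A\in u$, $uRx$ and $B\notin x$. Theorem~\ref{chartthm} gives a chart over the subformulae of $A$ and $B$ with $A\in\bigcap Z_1$ and $B\notin t_1$. Let $\sigma$ be its realization. As there are no modalities, $\sigma A$ is $(\theta A)^*$ and $\sigma B$ is $(\theta B)^*$. By \eqref{positive}, we have $\vdash_T\sigma A$. By Lemmata~\ref{negative} and~\ref{solovay}(iii), we have $\nvdash_T\sigma B$.

The remaining claims follow from Theorem~\ref{main} and Corollary~\ref{decidable}.
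\end{proof}

\subsection{The True Provability Logic of $\ha+\MP$}

The \emph{true provability logic} of $T$ is the set of $A\in\LB$ such that $\mathbb N\models\sigma A$ for every realization $\sigma$.

\begin{thm}
For $A\in\LB$, the following conditions are equivalent, and they are decidable:
\begin{itemize}
\item[\textup{(i)}] $A$ is in the true provability logic of $T$;
\item[\textup{(ii)}] $A\in c_1$ for every reflexive chart over the set of subformulae of $A$;
\item[\textup{(iii)}] $A$ follows by classical propositional logic from the theorems of $\M$ and the formulae $\Box B\to B$ with $B\in\LB^+$.
\end{itemize}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii). Let $\sigma$ be the realization of a reflexive chart. Since $\sigma A$ is true and $T$ is sound, Theorem~\ref{embed} shows that $(\theta A)^*$ is true. As $\lambda_0$ is true, the remark after \eqref{classical} gives $1'\Vdash\theta A$. This means that $A\in c_1$.

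(ii)$\Rightarrow$(iii). Suppose that (iii) fails, as witnessed by a classical valuation of the letters and the modalized formulae. The set $x$ of formulae true under this valuation is a prime theory with $xRx$ and $A\notin x$, and its type is terminal. Apply Theorem~\ref{chartthm} with $u=x$. In the resulting chart, $c_1$ is the type of $x$. So the chart is reflexive and $A\notin c_1$.

(iii)$\Rightarrow$(i). This follows from Proposition~\ref{sound} and the soundness of $T$.

Decidability follows as in Corollary~\ref{decidable}.
\end{proof}

\section{Conclusion}

We set out to apply the Solovay function with two provability predicates to a constructive theory that lacks the completeness principle. For Heyting Arithmetic with Markov's Principle, this has produced the following results.
\begin{itemize}
\item[(i)] The provability logic and the $\Sigma_1$-provability logic are the corresponding $\Box$-fragments of $\M$. Both are characterized by charts, and both are decidable.
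\item[(ii)] A propositional rule $A/B$ is admissible exactly when $\M$ proves $\Box A\to\Box B$, so admissibility is decidable.
\item[(iii)] The true provability logic is obtained from $\M$ by adding reflection and classical logic, and it is decidable too.
\item[(iv)] None of these objects distinguishes Markov's Principle from its primitive recursive form.
\end{itemize}
We have not given a transparent list of axiom schemes that avoids the auxiliary modality, and we leave this as a question.

\end{document}
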